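\documentclass[aps,pre,notitlepage,10pt,onecolumn,nofootinbib]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\qd}{q_\mathrm{d}}
\newcommand{\qe}{q_\mathrm{eq}}
\newcommand{\qm}{q_\mathrm{mg}}
\newcommand{\Td}{T_\mathrm{d}}
\newcommand{\Ts}{T_\mathrm{s}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Capp}{\mathrm{cap}}
\newcommand{\Sh}{\mathrm{shell}}

\begin{document}

\title{Lifetime of Equilibrium States in Mean-field Disordered Models:\\ Matching Bounds on Activated Escape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Below its dynamical temperature $\Td$, a mean-field glass of $N$ spins remains in an equilibrium state for a time of order $e^{N\Delta}$. Static arguments bound $\Delta$ only from below, and the available dynamical calculations break down before the escape is complete. We prove explicit lower and upper bounds on $\Delta$ for the Langevin dynamics of spherical spin glasses in the random first-order transition class, at every temperature of the clustered phase. For an open set of mixed models the two bounds coincide on an interval below $\Td$, which determines the lifetime exponent exactly. For all mixed models in the class they agree to leading order, and give $\Delta\propto(\Td-T)^{3/2}$ with an amplitude fixed by the plateau height and the mode-coupling exponent parameter. Pure $p$-spin models are degenerate and violate this law. For the pure $3$-spin model at the temperature recently studied by Charbonneau \emph{et al.}, we obtain $0.0092\le\Delta\le0.0102$. We also bound the time needed for complete thermalization.
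\end{abstract}

\maketitle

\section{Introduction}

In 1966, Griffiths, Weng, and Langer computed the lifetime of a metastable state of the mean-field Ising ferromagnet~\cite{GWL}. Its logarithm is $N$ times the free energy barrier along the magnetization. Two facts lie behind this result. Every escape must cross that barrier, and nothing else stands in the way, because the magnetization is the only slow variable.

In systems with a random first-order transition (RFOT)~\cite{KTW}, the overlap with the initial configuration replaces the magnetization, and the Franz--Parisi (FP) potential~\cite{FP} replaces the free energy. The first fact survives, but the second is in doubt. The configurations at a given overlap are themselves split into many glassy states, and the best state at one overlap need not be connected to the best state at the next.

\subsection{Activated escape in mean-field glasses: state of the art}

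\paragraph*{Static barriers -} Free energy barriers have long been used to bound relaxation times from below~\cite{MS,Franz}. Replica symmetry is known to break near the top of the FP potential~\cite{BF,DSW}. Counting critical points locates the saddles that surround a minimum~\cite{RBC,KD}, but does not say whether crossing one of them leads to relaxation.

\paragraph*{Dynamical methods -} Lopatin and Ioffe~\cite{LI} and Rizzo~\cite{Rizzo} computed the probability of particular families of rare trajectories. Charbonneau, Folena, Malatesta, Rizzo, and Zamponi~\cite{CFMRZ} then introduced a dynamical potential for reaching overlap $q$ in a fixed time, with $N\to\infty$ taken first. For the pure $3$-spin model they identified a convex regime, $q>\qm$, followed by a fibered regime and an instantonic one. Their replica symmetric (RS) equations reproduce the FP potential in the convex regime and are inadequate beyond it, so the escape rate is left undetermined. They regard the opposite order of limits as out of reach, and propose mixed models as a next step. The order of limits can matter even for quadratic landscapes~\cite{LRU}.

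\paragraph*{Rigorous bounds -} At low temperature the spectral gap is exponentially small~\cite{BAJ,GJ,BK}, which is a statement about the worst initial condition. For an equilibrium initial condition, El Alaoui, Montanari, and Sellke proved that the correlation function of pure models with large $p$ has an exponentially long plateau, with an unspecified exponent~\cite{EMS}. Upper bounds on equilibration times are available at high temperature, where nothing is activated~\cite{HMRW}. Exact activation exponents are known for the random energy model~\cite{FIKP} and for spiked matrices~\cite{GGY}.

\paragraph*{The problem -} What is missing is a proof that escape actually takes place at a given cost. We know of no spherical RFOT model for which the lifetime of an equilibrium state has been determined.

\subsection{Main results}

We study the unconditioned Langevin dynamics, started from an equilibrium configuration, at times $t=e^{N\theta}$. The four results below are proved without a replica or dynamical ansatz.

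\paragraph*{1. Two-sided bounds in the whole clustered phase -} The overlap stays at its plateau value for $\theta<\Delta_-$, and has left it for $\theta>\Delta_+$. Here $\Delta_-$ is the barrier of the FP potential $V$, and $\Delta_+$ is the barrier of an explicit \emph{flow potential} $U$. For $\theta>\Delta_++\Sigma$, with $\Sigma$ the complexity, the system has completely thermalized (Theorem~\ref{thm:bounds}).

\paragraph*{2. Exact lifetimes -} For an open set of mixed models, $\Delta_-=\Delta_+$ on an interval of temperatures below $\Td$. The lifetime exponent is then exactly the FP barrier, although the top of that barrier lies beyond the convex regime (Theorem~\ref{thm:onset}).

\paragraph*{3. The onset of activation -} For every mixed model in our class, both bounds are equal to
\begin{equation}\label{eq:law}
\frac{(2\qd\,\ep)^{3/2}}{3\sqrt{1-\lambda}}\left[1+\sqrt{\frac{\lambda}{2\lambda-1}}\,\right]+O(\ep^2),\qquad \ep=1-\frac{T}{\Td},
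\end{equation}
where $\qd$ is the plateau height at $\Td$ and $\lambda$ is the mode-coupling exponent parameter. The usual RS estimate has $2$ in place of the square bracket, and is too small.

\paragraph*{4. Pure models are anomalous -} Pure models have $\lambda=1/2$, where Eq.~\eqref{eq:law} diverges. Their lifetime exponent lies between multiples of $\ep^{5/4}$ and $\ep$. Our bounds do not match in this case, but for the model and temperature of Ref.~\cite{CFMRZ} they differ by about $10\%$ (Table~\ref{tab}).

\subsection{Structure of the paper}

Section~\ref{sec:methods} defines the models and the two potentials. Section~\ref{sec:calc} proves the dynamical bounds, and Sec.~\ref{sec:results} evaluates them. Section~\ref{sec:disc} discusses what remains open. Two technical calculations are given in the appendices.

\section{Methods}\label{sec:methods}

\subsection{The spherical spin glass}

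For $x,x'\in\mathbb R^N$, write $\la x,x'\ra=x\cdot x'/N$ and $|x|^2=\la x,x\ra$. The Euclidean norm is $\|x\|$. Configurations lie on the sphere $|x|=1$, whose uniform probability measure is $\mu_0$. The Hamiltonian $H_J$ is a centered Gaussian field with covariance $Nf(\la x,x'\ra)$, where $f$ is a polynomial with nonnegative coefficients and $f(0)=f'(0)=0$. We call the model \emph{pure} if $f$ is a monomial, and \emph{mixed} otherwise. Reference~\cite{CFMRZ} considers $f(q)=q^3/2$.

We absorb $\beta=1/T$ by setting $\cH=-\beta H_J$ and $\xi=\beta^2f$. The Gibbs measure is $\mu=e^{\cH}\mu_0/Z$. Langevin dynamics is the diffusion $X_t$ on the sphere with generator $\nabla^2+\nabla\cH\cdot\nabla$ and transition kernel $P_t$. It is reversible with respect to $\mu$.

Throughout, we assume that
\begin{equation}\label{eq:A}
\omega(q)=f''(q)(1-q)^2\quad\text{has $\omega'>0$ on $(0,q_\star)$ and $\omega'<0$ on $(q_\star,1)$, for some $q_\star\in(0,1)$.}
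\end{equation}
This holds whenever $f''$ is log-concave and $f''(0)=0$. In particular, it holds for pure models and for $p+(p+1)$ mixtures with $p\ge3$.

\subsection{Phase transitions and the Franz--Parisi potential}

The function $f'(q)(1-q)/q$ is the mean of $\omega(s)$ over $[0,q]$ with weight $(1-s)^{-2}$. It therefore has a unique maximum, at a point $\qd>q_\star$ where it equals $\omega$. The maximal value defines $\Td^2$. Writing $\xi_\mathrm{d}=f/\Td^2$, we have
\begin{equation}\label{eq:crit}
\xi_\mathrm{d}'(\qd)=\frac{\qd}{1-\qd},\qquad \xi_\mathrm{d}''(\qd)=\frac1{(1-\qd)^2},\qquad \xi_\mathrm{d}'''(\qd)=\frac{2\lambda}{(1-\qd)^3}.
\end{equation}
The last equation defines $\lambda$, and $\omega'(\qd)<0$ means that $\lambda<1$. Let
\begin{equation}
D(q)=\frac q{1-q}-\xi'(q),\qquad S(q)=\frac12\int_0^qD(s)\,ds=-\frac12\big[\xi(q)+q+\ln(1-q)\big].
\end{equation}
The static temperature $\Ts<\Td$ is the lowest one at which $S\ge0$ on $[0,1)$. From now on $\Ts<T<\Td$, so that $S>0$ on $(0,1)$.

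The plateau overlap $\qe$ is the largest zero of $D$, and the complexity is $\Sigma=S(\qe)$. By Eq.~\eqref{eq:A}, the inequality $\xi''(r)(1-r)^2>1$ holds exactly on an interval $(r_a,r_b)$, with $r_a<\qd<r_b<\qe$. The function $D$ is negative on $[\qd,\qe)$ and increasing on $[r_b,1)$.

For $\tau$ drawn from $\mu$, the configurations at overlap $q$ with $\tau$ have Gibbs weight $e^{-NV(q)+o(N)}$. The FP potential $V$ is continuous on $(-1,1)$, and is given by
\begin{align}
V(q)&=\tfrac12\xi(1)-\xi(q)-\inf_z\cP_q[z],\label{eq:V}\\
2\cP_q[z]&=\xi'(q^2)z(q^2)+\ln(1-q^2)+\int_{q^2}^1\Big[\xi''(s)z(s)+\frac1{z(s)}-\frac1{1-s}\Big]ds.\label{eq:CS}
\end{align}
The infimum runs over concave nonincreasing functions $z$ on $[q^2,1]$ that equal $1-s$ near $s=1$. Section~\ref{sec:plant} recalls the origin of this formula. We have $V(0)=0$ and $V(-q)\ge V(q)$ for $q>0$. The trial function $z=\min\{1-|q|,1-s\}$ gives $V(q)\ge S(|q|)$. In particular, $V(q)>\Sigma$ for all $q\ge\qd$ other than $\qe$. We define
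\begin{equation}
q_-=\sup\{q<\qe:V(q)\le\Sigma\}\in(0,\qd),\qquad \Delta_-=\max_{[q_-,\qe]}V-\Sigma.
\end{equation}

\subsection{The flow potential}

Let
\begin{equation}
\chi(r)=\min\{1-r,\ \xi''(r)^{-1/2}\},\qquad L(r)=\int_r^1\frac{\xi''(s)[1-s-\chi(s)]^2}{2(1-s)}\,ds.
\end{equation}
The relation
\begin{equation}\label{eq:qr}
q^2=r-\xi'(r)\chi(r)^2
\end{equation}
defines an increasing bijection between $r\in[0,\qe]$ and $q\in[0,\qe]$. Indeed, the derivative of its right side is $\xi'\xi'''/\xi''^2>0$ on $(r_a,r_b)$, and $1-\xi''(1-r)^2+2\xi'(1-r)>0$ elsewhere. With $r=r(q)$, set
\begin{align}
U(q)&=-\xi(q)-\xi'(r)\chi(r)+\tfrac12\big[\xi(r)+(1-r)\xi'(r)-\ln(1-r)\big]+L(r),\label{eq:U}\\
\Delta_+&=\max_{[0,\qe]}U-\Sigma.
\end{align}
If $\xi'(r)\chi(r)$ is written as $[(r-q^2)\xi'(r)]^{1/2}$, the right side of Eq.~\eqref{eq:U} is stationary in $r$. Hence
\begin{equation}\label{eq:force}
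U(\qe)=\Sigma,\qquad -U'(q)=\xi'(q)-\frac q{\chi(r(q))}.
\end{equation}
We show below that $U(q)$ is the cost of a family of distributions that can be deformed continuously as $q$ changes. The FP potential does not take this constraint into account.

\subsection{Planting}\label{sec:plant}

Following Refs.~\cite{ACO,EMS}, we work in the planted model. There $\tau\sim\mu_0$ and
\begin{equation}
\cH(x)=\tilde\cH(x)+N\xi(\la x,\tau\ra),
\end{equation}
where $\tilde\cH$ has covariance $N\xi$ and is independent of $\tau$. Given $\cH$, the law of $\tau$ is again $\mu$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with planted probability at most $e^{-cN}$, for some $c>0$ and all large $N$.

The planted law has density $Ze^{-N\xi(1)/2}$ with respect to the true joint law of $(\tau,\cH)$. For $T>\Ts$, $N^{-1}\ln Z\to\xi(1)/2$ in probability~\cite{Tal,Chen}. An event that holds w.o.p.\ therefore has probability tending to one in the true model. We also use the standard fact that, w.o.p., $|\nabla\tilde\cH|$ and the operator norm of the Hessian of $\tilde\cH$ are bounded by a constant on the ball $|x|\le2$ (see, e.g., Ref.~\cite{EMS}).

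We need an auxiliary field $y_h=h\tau+B_h$, where $(B_h)_{h\ge0}$ is an independent standard Brownian motion in $\mathbb R^N$. Adding $y_h\cdot x$ to $\cH$ gives the planted model with mixture $\xi_h(q)=\xi(q)+hq$. For a set $A$ of configurations, let $Z_h(A)=\int_Ae^{\cH(x)+y_h\cdot x}\mu_0(dx)$.

On the band $\la x,\tau\ra=q$, the planted term is constant. The remaining field is a spherical spin glass with covariance function $s\mapsto\xi_h(q^2+(1-q^2)s)$. By the Crisanti--Sommers formula~\cite{CS}, proved in Refs.~\cite{Tal,Chen}, its free energy together with the log-volume of the band converges to $\inf_z\cP_q[z]$, with $\xi_h$ in place of $\xi$. For $h=0$ this gives Eq.~\eqref{eq:V}.

Now take a closed interval $I$, the set $A_I=\{x:\la x,\tau\ra\in I\}$, and $\eta>0$. Gaussian concentration and the gradient bound show that, w.o.p.,
\begin{gather}
\ln Z_h(A_I)\le N\Big[\sup_{q\in I}\phi_h(|q|)+\eta\Big],\qquad \phi_h(q)=\tfrac12\xi_h(1)+\tfrac12hq-S(q),\label{eq:bandh}\\
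|\ln Z-N\xi(1)/2|\le N\eta,\qquad \ln\mu(A_I)\le-N\big[\inf_IV-\eta\big].\label{eq:band}
\end{gather}
Equation~\eqref{eq:bandh} uses the same trial function as the bound $V\ge S$. At fixed $\eta$, its constant $c$ is uniform over bounded $h$. The upper bound on $Z$ is the case $h=0$ of Eq.~\eqref{eq:bandh}, and the lower bound follows from the planted density.

\section{Lifetime Calculation}\label{sec:calc}

\begin{theorem}\label{thm:bounds}
Assume Eq.~\eqref{eq:A} and $\Ts<T<\Td$. Let $X_0=\tau\sim\mu$ and $t=e^{N\theta}$, with $\theta>0$ fixed. The following hold as $N\to\infty$, in probability over the disorder, $\tau$, and the thermal noise.
\begin{enumerate}
\item[(a)] If $\theta<\Delta_-$, then $\la X_t,\tau\ra\to\qe$.
\item[(b)] If $\theta>\Delta_+$, then $|\la X_t,\tau\ra|<q_-<\qd$ with probability tending to one.
\item[(c)] If $\theta>\Delta_++\Sigma$, then $P_t(\tau,\cdot)$ converges to $\mu$ in total variation.
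\end{enumerate}
\end{theorem}

The proof follows the idea of canonical paths~\cite{JS}. We build a random path from $\tau$ to a configuration that is independent of $\tau$, and bound its density at each point. Reversibility then converts the density bound into a time scale.

\subsection{A continuous family of samplers}

The path is indexed by $r\in(0,1)$. Let $h=h(r)$ equal $D(r)$ for $r\ge\qe$, and zero otherwise. Define $q=q(r)$ by Eq.~\eqref{eq:qr} with $\xi_h$ in place of $\xi$, and set
\begin{equation}\label{eq:F}
F(r)=\xi_h(q)+\xi_h'(r)\chi(r)+\frac12\ln(1-r)+\frac12\int_r^1\xi''(s)(1-s)\,ds-L(r).
\end{equation}
For $r\ge\qe$, substitution gives $q=r$ and $F=\phi_h(r)$. For $r\le\qe$, it gives $F=\xi(1)/2-U(q)$.

\begin{proposition}\label{prop:sampler}
Fix $\eta>0$ and $0<r_{\min}<\qe<r_{\max}<1$. There are random configurations $\sigma(r)$, $r\in[r_{\min},r_{\max}]$, each a function of $(\tau,\cH,y_{h(r)})$ and of a common auxiliary noise, with the following properties.
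\begin{enumerate}
\item[(i)] For each $r$ there is an event $\cG(r)$, determined by the same variables and holding w.o.p., on which $|\la\sigma(r),\tau\ra-q(r)|\le\eta$. Moreover,
\begin{equation}\label{eq:density}
\mathbb P\big(\sigma(r)\in dx,\ \cG(r)\,\big|\,\tau,\cH,y_h\big)\le e^{\cH(x)+y_h\cdot x-N[F(r)-\eta]}\mu_0(dx).
\end{equation}
\item[(ii)] For every $\delta>0$ there is $\delta'>0$ such that $|r-r'|\le\delta'$ implies $|\sigma(r)-\sigma(r')|\le\delta$ w.o.p.
\item[(iii)] For every $\delta>0$, a bounded number of further steps, each of length at most $\delta$ w.o.p., joins $\sigma(r_{\min})$ to a configuration that is independent of $\tau$ given $\cH$. The intermediate points obey Eq.~\eqref{eq:density} with $h=0$ and with $F(r_{\min})-\xi(q(r_{\min}))$ in place of $F$.
\end{enumerate}
\end{proposition}

The construction is given in Appendix~\ref{app:sampler}. Integrating Eq.~\eqref{eq:density} over the band shows that $V\le U$ on $[0,\qe]$. In particular, $V(\qe)=\Sigma$.

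\subsection{Nearby configurations at long times}

\begin{lemma}\label{lem:step}
Suppose that the Hessian of $\cH$ on the sphere is bounded by a constant. There is a constant $C$ such that, for $t\ge3$ and $|x-x'|\le\delta\le1$,
\begin{align}
|P_tg(x)-P_tg(x')|^2&\le CNe^{CN\delta^2}\Phi_g(x),&\mu(\Phi_g)&\le\mu(g^2)/t,\label{eq:L2}\\
\|P_t(x,\cdot)-P_t(x',\cdot)\|_\mathrm{TV}^2&\le CNe^{CN\delta^2}\Phi(x),&\mu(\Phi)&\le N/t.\label{eq:TV}
\end{align}
Here $g$ is any bounded function, and the functions $\Phi_g,\Phi\ge0$ do not depend on $x'$.
\end{lemma}

\begin{proof}
The Bakry--\'Emery curvature is bounded below by a constant. Two standard inequalities follow~\cite{BGL,Wang}. The first is $\|\nabla P_1g\|\le CP_1\|\nabla g\|$. The second is Wang's Harnack inequality, $[P_1g(x'')]^2\le e^{C\|x-x''\|^2}P_1(g^2)(x)$. Integrating the gradient along the geodesic from $x$ to $x'$ gives
\begin{equation}\label{eq:harnack}
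|P_1g(x)-P_1g(x')|^2\le CNe^{CN\delta^2}P_1(\|\nabla g\|^2)(x).
\end{equation}
Apply this to $P_{t-1}g$. The spectral theorem gives $\mu(\|\nabla P_{t-1}g\|^2)\le\mu(g^2)/(t-1)$, and $P_1$ preserves $\mu$. This proves Eq.~\eqref{eq:L2}, after adjusting $C$.

For Eq.~\eqref{eq:TV}, let $p_s$ be the density of $P_s$ with respect to $\mu$, and set
\[
J_s(x)=\int\frac{\|\nabla_xp_s(x,x'')\|^2}{p_s(x,x'')}\,\mu(dx'').
\]
By the Cauchy--Schwarz inequality, $\|\nabla P_sg\|^2\le J_s$ whenever $|g|\le1$. The entropy $\iint p_s\ln p_s\,d\mu\,d\mu$ is nonnegative and has derivative $-\mu(J_s)$. At $s=1$ it is at most $CN$, because Harnack's inequality gives $\mu(p_1(x,\cdot)^2)\le e^{CN}$. Hence $\mu(J_s)\le CN/(t-2)$ for some $s\in[1,t-1]$. Apply Eq.~\eqref{eq:harnack} to $P_sg$ and take the supremum over $|g|\le1$. This proves the bound at time $s+1\le t$, and the total variation distance does not increase with time.
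\end{proof}

\subsection{Equilibration within the state}

The first part of the path, $r\ge\qe$, turns out to have no cost. Let $\nu$ be the law of $\sigma(\qe)$ given $(\tau,\cH)$, restricted to $\cG(\qe)$. By Eqs.~\eqref{eq:band} and \eqref{eq:density}, w.o.p.,
\begin{equation}\label{eq:nu}
\nu\le e^{N(\Sigma+2\eta)}\mu.
\end{equation}

\begin{proposition}\label{prop:state}
Let $\theta>0$. If $r_{\max}$ is close enough to one, and $\eta$ is then small enough, there is $c>0$ such that $\|P_t(\tau,\cdot)-\nu P_t\|_\mathrm{TV}\le e^{-cN}$ w.o.p.
\end{proposition}

\begin{proof}
\emph{Setup.} Choose $\delta$ so small that $C\delta^2<\theta/2$, $\qd+2\delta<\qe$, and $D<0$ on $[\qd-\delta,\qd]$. Take $1-r_{\max}\le\delta^2/4$ and $\eta\le\delta^2/4$. Choose a mesh $r_{\max}=r_1>\dots>r_n=\qe$, and write $\sigma_0=\tau$, $\sigma_j=\sigma(r_j)$, $h_j=h(r_j)$, and $F_j=\phi_{h_j}(r_j)$. By Proposition~\ref{prop:sampler}, a fine enough mesh makes all steps $|\sigma_j-\sigma_{j-1}|$ at most $\delta$, w.o.p. Define
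\[
\Capp(x)=\{x':\la x,x'\ra\ge\qd\},\qquad \Sh(x)=\{x':|\la x,x'\ra-\qd|\le\delta\}.
\]
Since $\phi_h'=(h-D)/2$, the maximum of $\phi_{h_j}$ on $[\qd-\delta,1)$ is $F_j$. On the shell, $\phi_{h_j}$ is lower than $F_j$ by at least $S(\qd+\delta)-\Sigma>0$. Equation~\eqref{eq:bandh} therefore gives $Z_{h_j}(\Capp(\tau))\le e^{N(F_j+\eta)}$ w.o.p., as well as
\begin{equation}\label{eq:shell}
\mathbb P\big(Z_{h_j}(\Sh(\tau))>e^{NF_j}\big)\le e^{-c_1N}.
\end{equation}
The constant $c_1>0$ depends on $\delta$ and $r_{\max}$, but not on $\eta$ or on the mesh. We take $3\eta<\min\{c_1,\theta/4\}$.

\emph{The points $\sigma_j$ are nearly at equilibrium.} Let $\cE_j$ be the event that $\cG(r_j)$ holds and that $Z_{h_j}(\Capp(\sigma_j))\le e^{N(F_j+2\eta)}$. On this event, $\tau\in\Capp(\sigma_j)$. Write $h=h_j$, and let $\mathcal N_h$ be the density of $B_h$. For $x$ and $\tau$ on the sphere,
\[
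\mathcal N_h(y-h\tau)\,e^{y\cdot x}=\mathcal N_h(y-hx)\,e^{y\cdot\tau}.
\]
Multiply Eq.~\eqref{eq:density} by $\mu(d\tau)\mathcal N_h(y-h\tau)\,dy$ and integrate over $\tau\in\Capp(x)$. By the identity above, the result is $e^{-N(F_j-\eta)}Z_h(\Capp(x))\,\mu(dx)\mathcal N_h(y-hx)\,dy$. Hence
\begin{equation}\label{eq:typ}
\mathbb P\big((\sigma_j,y_h)\in\cdot\,,\ \cE_j\,\big|\,\cH\big)\le e^{3N\eta}\,\mathbb P\big((\tau,y_h)\in\cdot\,\big|\,\cH\big).
\end{equation}
For $h_j=0$ the same calculation applies with $y=0$. Equation~\eqref{eq:typ} extends to every $h<h_j$, because $y_h$ is $(h/h_j)y_{h_j}$ plus an independent Brownian bridge.

\emph{The events $\cE_j$ hold w.o.p.} We argue by induction on $j$. Since the steps are at most $\delta$,
\[
\Capp(\sigma_j)\subset\Capp(\tau)\cup\bigcup_{i<j}\Sh(\sigma_i).
\]
For $1\le i<j$, Eqs.~\eqref{eq:shell} and \eqref{eq:typ} give $Z_{h_j}(\Sh(\sigma_i))\le e^{NF_j}$, except with probability at most $\mathbb P(\cE_i^c)+e^{-(c_1-3\eta)N}$. The case $i=0$ is Eq.~\eqref{eq:shell} itself. Thus $Z_{h_j}(\Capp(\sigma_j))\le(j+1)e^{N(F_j+\eta)}$ w.o.p., which proves the claim for $j$. The error $\eta$ does not accumulate from step to step.

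\emph{Conclusion.} Apply Eq.~\eqref{eq:TV} to each pair $(\sigma_j,\sigma_{j+1})$, and average using Eq.~\eqref{eq:typ}. On the good events, the mean square distance between $P_t(\sigma_j,\cdot)$ and $P_t(\sigma_{j+1},\cdot)$ is at most $CN^2e^{N(3\eta+C\delta^2-\theta)}$, which is exponentially small. Sum over the $n$ steps, average over the auxiliary variables, and use Markov's inequality.
\end{proof}

\subsection{Confinement}

We now prove Theorem~\ref{thm:bounds}(a). Let $q^*\in(q_-,\qe)$ be a point at which $V=\Sigma+\Delta_-$. Let $g$ be a smooth function of the overlap with $\tau$ that goes from one to zero across a narrow window around $q^*$. Then $\nu(g)=0$. If the window is narrow enough, Eq.~\eqref{eq:band} gives $\mu(\|\nabla g\|^2)\le e^{-N(\Sigma+\Delta_--2\eta)}$ w.o.p.

The spectral theorem gives $\mu((P_tg-g)^2)\le t\,\mu(\|\nabla g\|^2)$. With Eq.~\eqref{eq:nu} and the Cauchy--Schwarz inequality, we obtain
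\[
(\nu P_tg)^2\le e^{N(\Sigma+2\eta)}\,t\,\mu(\|\nabla g\|^2)\le e^{N(\theta-\Delta_-+4\eta)}.
\]
For $\theta<\Delta_-$ and small $\eta$, the measure $\nu P_t$ thus gives vanishing weight to the overlaps below the window.

Among the remaining overlaps, those at a fixed distance from $\qe$ have $V\ge\Sigma+c_2$ for some $c_2>0$. They also have vanishing weight when $3\eta<c_2$, because $\nu P_t\le e^{N(\Sigma+2\eta)}\mu$. Proposition~\ref{prop:state} transfers both statements to $P_t(\tau,\cdot)$. \qed

\subsection{Escape and thermalization}

We next prove Theorem~\ref{thm:bounds}(b) and (c). Continue the path from $r=\qe$ to $r_{\min}$, and then along the steps of Proposition~\ref{prop:sampler}(iii). Choose $r_{\min}$ so that $\xi(q(r_{\min}))\le\eta$. Restrict to the event that all density bounds apply and all steps are at most $\delta$. Given $(\tau,\cH)$, the law of each point except the last is then at most $e^{N(\Sigma+\Delta_++3\eta)}\mu$, w.o.p.

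Let $\pi_0$ be the law of the last point given $\cH$, and let $\pi=\pi_0P_t$. This measure does not depend on $\tau$. Average Eq.~\eqref{eq:L2} over each step, sum over the steps, and use Proposition~\ref{prop:state}. Since $\delta$ and $\eta$ are arbitrarily small, for every $\eta'>0$ we find that w.o.p.
\begin{equation}\label{eq:master}
|P_tg(\tau)-\pi(g)|\le e^{-cN}+e^{N(\Sigma+\Delta_+-\theta+\eta')/2}\,\mu(g^2)^{1/2}\qquad\text{for all }|g|\le1.
\end{equation}
Equations~\eqref{eq:band} and \eqref{eq:master} therefore hold in the true model with probability tending to one.

If $\theta>\Sigma+\Delta_+$, then $P_t(\tau,\cdot)$ is close to $\pi$ in total variation for most $\tau$. Averaging over $\tau\sim\mu$ shows that $\pi$ is close to $\mu$. This proves (c).

For (b), let $g$ be the indicator of $|\la x,\tau\ra|\ge q_-$. Since $V\ge\Sigma$ on this set, $\mu(g^2)\le e^{-N(\Sigma-\eta')}$. The right side of Eq.~\eqref{eq:master} then vanishes for $\theta>\Delta_++2\eta'$. It remains to bound $\pi(g)$. The Cauchy--Schwarz inequality for second-moment matrices gives
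\[
\iint\la x,\tau\ra^2\,\pi(dx)\mu(d\tau)\le\Big[\iint\la\tau,\tau'\ra^2\,\mu(d\tau)\mu(d\tau')\Big]^{1/2}.
\]
The right side tends to zero, because $V>0$ away from $q=0$. Hence $\pi(g)\to0$ in probability. \qed

\section{Analytical Results}\label{sec:results}

\begin{theorem}\label{thm:onset}
Assume Eq.~\eqref{eq:A}, and let $\ep=1-T/\Td\downarrow0$.
\begin{enumerate}
\item[(a)] For a mixed model, $1/2<\lambda<1$. Both $\Delta_-$ and $\Delta_+$ are given by Eq.~\eqref{eq:law}, and $\Delta_+-\Delta_-=O(\ep^{5/2})$.
\item[(b)] If $2f''(\qd)f''''(\qd)>3f'''(\qd)^2$, then $\Delta_-=\Delta_+$ for all sufficiently small $\ep>0$.
\item[(c)] For the pure $p$-spin model, with $r_a$ evaluated at $\Td$,
\begin{equation}\label{eq:pure}
\Delta_-\sim\frac{2(p-2)}5\left[\frac{2304\,(p-2)^3}{p^2(p-1)^5}\right]^{1/4}\ep^{5/4},\qquad
\Delta_+\sim\frac{(p-2)\qd}p\left[1-\Big(\frac{r_a}{\qd}\Big)^{p/2}\right]\ep.
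\end{equation}
\end{enumerate}
\end{theorem}

The proof occupies Secs.~\ref{sec:convex}--\ref{sec:puremodels}. We use the abbreviations
\[
\qm=q(r_b),\qquad x=q-\qd,\qquad \gamma=\frac{1-\lambda}{(1-\qd)^3},\qquad s_0=\frac{2\ep\,\qd}{1-\qd}.
\]

\subsection{Convex regime}\label{sec:convex}

Let $z_0(s)=\chi(\max\{s,r(q)\})$. Substitution into Eq.~\eqref{eq:CS} gives
\begin{equation}\label{eq:z0}
U(q)=\tfrac12\xi(1)-\xi(q)-\cP_q[z_0].
\end{equation}
If $z_0$ is concave, it is an admissible trial function. Then $V\ge U$, and hence $V=U$. This is the case for $\qm\le q\le\qe$, which is the convex regime of Ref.~\cite{CFMRZ}. There
\[
U(q)=-\xi(q)+\frac12\Big[\xi(r)-\frac{r-q^2}{1-r}-\ln(1-r)\Big],\qquad q^2-r^2=(1-r)^2D(r).
\]
At $q=r$, this expression for $U$ equals $S(r)$ and has $q$-derivative $D(r)$. Therefore $U(q)=S(r)+O(D(r)^2)$.

By Eq.~\eqref{eq:crit}, $D(\qd+x)=\gamma x^2-s_0+O(\ep^2+\ep|x|+|x|^3)$. Also $r_b-\qd=O(\ep)$, because $\omega'(\qd)<0$. Integrating $D/2$ gives
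\begin{equation}\label{eq:convex}
U(\qm)-\Sigma=\tfrac13s_0^{3/2}\gamma^{-1/2}+O(\ep^2).
\end{equation}
Since $S$ decreases on $[r_b,\qe]$, $U$ nowhere exceeds $U(\qm)+O(\ep^2)$ in this regime.

\subsection{Fibered regime}

For $r_a\le r\le r_b$, Eq.~\eqref{eq:qr} reads $q^2=r-f'(r)/f''(r)$, which does not involve the temperature. At $r=\qd$ it gives $q=\qd$ and $dq/dr=\lambda$. Thus $0<\qm-\qd=O(\ep)$. In this regime the two potentials are very close.

\begin{lemma}\label{lem:compare}
Let $\ell=r_b-r(q)\ge0$ and $\ep$ be small. Then $0\le U(q)-V(q)\le C\ell^5$, and $U(q)=V(q)$ if $\chi$ is concave on $[r(q),r_b]$. For pure models,
\[
U(q)-V(q)=\kappa\,\ell^5\,[1+O(\ell+\ep)],\qquad \kappa=\frac{p^2(p-1)^5}{23040\,(p-2)^2}.
\]
\end{lemma}

The proof is given in Appendix~\ref{app:compare}. We also need a global bound on the slope of $U$. With $u=q^2/r$, Eq.~\eqref{eq:qr} gives
\begin{equation}\label{eq:CSchwarz}
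\Big(\frac q\chi\Big)^2=\xi'(r)\,\frac u{1-u}\ \ge\ (1-\ep)^2\,\xi'(r)\xi'(u)\ \ge\ (1-\ep)^2\,\xi'(q)^2.
\end{equation}
The first inequality is the definition of $\Td$, and is strict unless $u=\qd$. The second is the Cauchy--Schwarz inequality for the series $\xi'$. It is an equality for pure models, and is strict for mixed models unless $r=u$. By Eq.~\eqref{eq:force}, it follows that
\begin{equation}\label{eq:slope}
-U'(q)\le\ep\,\xi'(q).
\end{equation}

\subsection{Mixed models}

Weight each degree $p$ by its contribution to $f'(\qd)$. By Eq.~\eqref{eq:crit}, the variance of $p$ under these weights is $\qd(2\lambda-1)/(1-\qd)^2$. Hence $\lambda>1/2$ for mixed models, and $\lambda=1/2$ for pure ones.

For a mixed model at $\Td$, Eq.~\eqref{eq:CSchwarz} is strict for $0<q<\qd$, so that $U$ increases strictly there. By continuity in $T$, the maximizers of $U$ tend to $\qd$ as $\ep\to0$. A local expansion is therefore enough.

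Let $W(q)=q\,\xi_\mathrm{d}''(r)^{1/2}$, with $q^2=r-f'(r)/f''(r)$. Then $W^2=r\xi_\mathrm{d}''-\xi_\mathrm{d}'$, and differentiation gives $W'(q)=r\,\xi_\mathrm{d}''(r)^{3/2}/\xi_\mathrm{d}'(r)$. Using Eq.~\eqref{eq:crit} and $dq/dr=\lambda$, we find at $q=\qd$
\[
W=\frac{\qd}{1-\qd},\qquad W'=\frac1{(1-\qd)^2},\qquad W''=\frac{3\lambda-1}{\lambda(1-\qd)^3}.
\]
For $q\le\qm$ near $\qd$, Eq.~\eqref{eq:force} thus becomes
\begin{equation}
-U'(q)=\frac{\xi_\mathrm{d}'(q)}{(1-\ep)^2}-\frac{W(q)}{1-\ep}=\frac12\Big[s_0-\frac{2\lambda-1}\lambda\,\gamma x^2\Big]+O(\ep^2+\ep|x|+|x|^3).
\end{equation}
The maximum of $U$ lies at a point $q^*$ with $\qd-q^*=O(\sqrt\ep)$, and
\[
U(q^*)-U(\qm)=\frac13s_0^{3/2}\gamma^{-1/2}\sqrt{\frac\lambda{2\lambda-1}}+O(\ep^2).
\]
Adding Eq.~\eqref{eq:convex} gives Eq.~\eqref{eq:law} for $\Delta_+$.

On $[q^*,\qm]$, $U-\Sigma$ is at least a positive multiple of $\ep^{3/2}$, while $U-V=O(\ep^{5/2})$ by Lemma~\ref{lem:compare}. Hence $q_-<q^*$ and $\Delta_+-\Delta_-=O(\ep^{5/2})$. This proves Theorem~\ref{thm:onset}(a).

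The condition in Theorem~\ref{thm:onset}(b) says that $(f'')^{-1/2}$ has a negative second derivative at $\qd$. It fails for pure models, so the preceding analysis applies. For small $\ep$, $\chi$ is then concave on $[r(q^*),r_b]$, and $V(q^*)=U(q^*)$. This proves (b). In this case the lifetime exponent is exactly
\begin{equation}\label{eq:exact}
\Delta=\max_q\int_q^{\qe}\Big[\xi'(q')-\frac{q'}{\chi(r(q'))}\Big]dq'.
\end{equation}

An example is
\begin{equation}
f(q)=\tfrac1{30}\,(5q^2+32q^3+16q^8).
\end{equation}
The function $\omega'/(1-q)=(1-q)f'''-2f''$ is positive at $q=0$ and negative at $q=1$. Its derivative is $-19.2+896q^4-1433.6q^5\le-8$, so Eq.~\eqref{eq:A} holds. At $q=1/2$ we have $(f',f'',f''',f'''')=(1,4,12,56)$. Thus $\qd=1/2$, $\Td=1$, and $\lambda=3/4$, and the condition in (b) reads $448>432$. All these inequalities are strict, so they persist when the three coefficients are perturbed.

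\subsection{Pure models}\label{sec:puremodels}

For pure models, $1-u=\xi''(r)\chi(r)^2/(p-1)$ and $\qd=(p-2)/(p-1)$. Hence $u=\qd$ exactly when $r_a\le r\le r_b$. Equation~\eqref{eq:slope} is an equality on this whole range, where $q^2=\qd r$ and
\begin{equation}\label{eq:flat}
U(q)=U(\qm)+\ep\,[\xi(\qm)-\xi(q)].
\end{equation}
For $0<r<r_a$, Eq.~\eqref{eq:slope} still holds, and $-U'$ converges to a strictly negative limit as $\ep\to0$. With Eq.~\eqref{eq:convex}, this gives $\Delta_+\sim\ep\,[\xi_\mathrm{d}(\qd)-\xi_\mathrm{d}(\sqrt{\qd r_a})]$. Since $\xi_\mathrm{d}'(\qd)=p-2$, this is the second formula in Eq.~\eqref{eq:pure}.

Equation~\eqref{eq:flat} and Lemma~\ref{lem:compare} give, for small $\ell$,
\[
V(q)-\Sigma=[U(\qm)-\Sigma]+\frac{p-2}2\,\ep\ell\,[1+o(1)]-\kappa\ell^5\,[1+o(1)].
\]
The first term is positive and $O(\ep^{3/2})$. The right side first vanishes at $\ell^4\sim(p-2)\ep/(2\kappa)$, which locates $q_-$. Its maximum lies at $\ell^4\sim(p-2)\ep/(10\kappa)$, and is asymptotic to $\frac25(p-2)\ep\ell$. This completes the proof of Theorem~\ref{thm:onset}. \qed

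The upper bound has a closed form at every temperature. By Eq.~\eqref{eq:CSchwarz}, $U'$ has the sign of $D(u)$, and $u\ge\qd$. The maximum of $U$ therefore lies at $u=\qe$. That is,
\begin{equation}\label{eq:pureclosed}
\Delta_+=U\big(\sqrt{\qe\bar r}\,\big)-\Sigma,\qquad\text{where $\bar r$ is the smaller root of }\ \bar r^{\,p-2}(1-\bar r)^2=\qe^{p-2}(1-\qe)^2.
\end{equation}

Consider now $f=q^3/2$ and $T=1/1.695$, as in Ref.~\cite{CFMRZ}. Evaluating the formulas above gives
\[
\qe=0.63400,\quad r_a=0.16734,\quad r_b=0.53378,\quad \bar r=0.1063,\quad L(\bar r)=0.002545,\quad \Sigma=0.002520,
\]
and hence $\max U=0.01270$. For the lower bound, take $q=0.3$ and the trial function
\[
z(s)=\min\{0.771,\ 0.883-0.8s,\ 1-s\}.
\]
It gives $V(0.3)\ge0.01173$. Moreover $q_-<0.3$, because $S>\Sigma$ on $[0.3,\qe)$. Table~\ref{tab} compares the resulting window with two customary estimates. Both lie outside it.

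\begin{table}[h]
\begin{ruledtabular}
\begin{tabular}{lc}
Quantity & Value\\ \colrule
RS barrier, $\max_{[0,\qe]}S-\Sigma$ & $0.0071$\\
Lower bound on the lifetime exponent & $0.0092$\\
Upper bound on the lifetime exponent, $\Delta_+$ & $0.0102$\\
Free energy gap between threshold and equilibrium states & $0.0112$\\
Upper bound on the thermalization exponent, $\Delta_++\Sigma$ & $0.0127$
\end{tabular}
\end{ruledtabular}
\caption{Exponents for $f=q^3/2$ at $T=1/1.695$, all evaluated from closed formulas. The threshold gap, in units of $T$, is $\frac12[\xi(r_b)+(1-r_b)\xi'(r_b)-\ln(1-r_b)]-\frac23r_b\,\xi''(r_b)^{1/2}-\Sigma$.}
\label{tab}
\end{table}

\section{Discussion and Speculations}\label{sec:disc}

Reference~\cite{CFMRZ} connected static and dynamical descriptions within the basin of an equilibrium state, and left the escape rate open. Theorem~\ref{thm:bounds} follows the dynamics out of the basin and all the way to equilibrium. Theorem~\ref{thm:onset} determines the lifetime exponent exactly for an open set of mixed models near $\Td$, and to leading order for all mixed models that satisfy Eq.~\eqref{eq:A}.

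The mechanism can be read from Eq.~\eqref{eq:z0}. Statics optimizes over concave profiles $z$, whereas a continuous path can follow the marginal profile $\chi$. Near $\Td$, a mixed model crosses its barrier within a distance of order $\ep^{1/2}$, over which the two profiles barely differ. In a pure model at $\Td$, the flow potential is exactly flat along the marginal direction. The fifth-order difference between $U$ and $V$ then controls the FP barrier. The model usually taken as the RFOT prototype is thus atypical in its activated dynamics.

Several questions remain open. First, the true exponent of pure models near $\Td$ is only confined between the powers $5/4$ and $1$. Second, the thermalization bound exceeds the lifetime bound by $\Sigma$. We expect the overlap to fall to zero as soon as the state decays, but we have not proved it. Third, our paths are a device for bounding times. They need not resemble typical escape trajectories, so they neither confirm nor exclude the hub states conjectured in Ref.~\cite{CFMRZ}. Finally, we have not computed the finite-time dynamical potential, whose long-time limit could differ from $\Delta$.

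\appendix

\section{Construction of the Samplers}\label{app:sampler}

We prove Proposition~\ref{prop:sampler}. Growing a configuration by orthogonal increments goes back to Refs.~\cite{Subag,EMSopt}, and the initial fixed-point phase to Ref.~\cite{Sellke}. Adding Gaussian noise to the increments is in the spirit of stochastic localization samplers~\cite{EMSsamp,HMP}. What we need in addition is a density bound that remains valid where those samplers fail to reach equilibrium, together with continuity in $r$.

In this appendix, $o(1)$ denotes a quantity that is w.o.p.\ smaller than any fixed positive number.

\subsection{The iteration}

Let $G(x)=\tilde\cH(x)+B_h\cdot x$. This field has covariance $N\xi_h$ and is independent of $\tau$. Fix radii $q^2=\rho_0<\rho_1<\dots<\rho_K=1$. Split each increment as $\rho_{k+1}-\rho_k=d_k+n_k$, with $d_k,n_k\ge0$ and $d_{K-1}=0$. Put
\[
e_0=\xi_h'(\rho_0),\qquad e_k=\xi_h'(\rho_k)-\xi_h'(\rho_{k-1})\quad(k\ge1).
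\]
Let $w_0,\dots,w_{K-1}$ be independent standard Gaussian vectors. Start from $m_0=q\tau$ and $E_0=\mathrm{span}(m_0)$.

At step $k$, let $b_k$ be the projection of $\nabla G(m_k)$ orthogonal to $E_k$, and let $u_k=b_k/|b_k|$. Let $v_k$ be the normalized projection of $w_k$ orthogonal to $E_k$ and $u_k$. Set
\begin{equation}
m_{k+1}=m_k+\sqrt{d_k}\,u_k+\sqrt{n_k}\,v_k,\qquad E_{k+1}=\mathrm{span}(E_k,u_k,v_k).
\end{equation}
Then $\la m_j,m_k\ra=\rho_{\min(j,k)}$ exactly, and $|v_k-w_k|=o(1)$. The output is
\[
\sigma=Y/|Y|,\qquad Y=m_{K-1}+\sqrt{n_{K-1}}\,w_{K-1}.
\]
It satisfies $|\sigma-m_K|=o(1)$, and hence $\la\sigma,\tau\ra=q+o(1)$.

\subsection{The energy}

We use Gaussian conditioning, as in Ref.~\cite{Bolt}. Given the past, $m_k$ and $E_k$ are fixed. Step $k$ reveals the linear functionals
\[
\Lambda_k(v)=v\cdot[\nabla G(m_k)-\nabla G(m_{k-1})]=v\cdot b_k,\qquad v\perp E_k,
\]
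where the second gradient is omitted for $k=0$. For fixed points $x,x'$,
\begin{align*}
\mathrm{Cov}\big(v\cdot\nabla G(x),G(x')\big)&=\xi_h'(\la x,x'\ra)\,v\cdot x',\\
\mathrm{Cov}\big(v\cdot\nabla G(x),v'\cdot\nabla G(x')\big)&=\xi_h'(\la x,x'\ra)\,v\cdot v'+\xi''(\la x,x'\ra)\,(v\cdot x')(v'\cdot x)/N.
\end{align*}
Take $j\le k$, $v\perp E_k$, and $v'\perp E_j$. The last term then vanishes for all the points involved. Using $\la m_j,m_k\ra=\rho_{\min(j,k)}$, we obtain
\[
\mathrm{Cov}\big(\Lambda_k(v),\Lambda_j(v')\big)=\delta_{jk}\,e_k\,v\cdot v',\qquad \mathrm{Cov}\big(\Lambda_k(v),G(m_K)\big)=e_k\,v\cdot m_K.
\]
Given the past, $b_k$ is thus an isotropic Gaussian vector in $E_k^\perp$, and $|b_k|^2=e_k+o(1)$. Given the whole history, $G(m_K)$ is Gaussian with mean $\sum_kb_k\cdot m_K$ and variance at most $N\xi_h(1)$. The gradient bound then yields
\begin{equation}\label{eq:energy}
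\frac{\cH(\sigma)+y_h\cdot\sigma}N=\xi_h(q)+\sum_k\sqrt{d_ke_k}+o(1).
\end{equation}

\subsection{The entropy}

Fix $G$ and $m_0$. The variables $(w_0,\dots,w_{K-2},Y)$ have joint density
\[
\mathsf p=n_{K-1}^{-N/2}\prod_{k=0}^{K-1}\mathcal N_1(w_k).
\]
We compare it with a normalized conditional density $\mathsf q(w_0,\dots,w_{K-2}\,|\,Y)$. Under $\mathsf q$, the $w_k$ are drawn in order, as Gaussian vectors with
\[
\text{mean }\ \frac{\sqrt{n_k}}{1-\rho_k}\,(Y-m_k),\qquad\text{variance }\ 1-a_k\ \text{ per coordinate},\qquad a_k=\frac{n_k}{1-\rho_k}<1.
\]
This is well defined, because $m_k$ depends only on $w_0,\dots,w_{k-1}$.

For the actual iteration, $|Y-m_k|^2=1-\rho_k+o(1)$ and $\la w_k,Y-m_k\ra=\sqrt{n_k}+o(1)$. The squared distance from $w_k$ to the above mean is therefore $1-a_k+o(1)$. It follows that $N^{-1}\ln(\mathsf p/\mathsf q)=-\frac12\ln(2\pi e)-\mathsf s+o(1)$, where
\begin{equation}\label{eq:entropy}
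\mathsf s=\frac12\ln n_{K-1}-\frac12\sum_{k\le K-2}\ln(1-a_k)=\frac12\ln(1-\rho_0)-\frac12\sum_{k\le K-2}\ln\Big(1+\frac{d_k}{1-\rho_{k+1}}\Big).
\end{equation}
Restrict to the event $\mathsf p/\mathsf q\le M$, and integrate out $w_0,\dots,w_{K-2}$. Since $\mathsf q$ is normalized, the restricted law of $Y$ has Lebesgue density at most $M$. This holds for every $G$ and $m_0$.

We also have $|Y|=1+o(1)$, and the ball $|Y|\le1$ has volume at most $(2\pi e)^{N/2}$. For any $\eta>0$, there is thus an event holding w.o.p.\ on which the law of $\sigma$ is at most $e^{-N(\mathsf s-\eta/4)}\mu_0$. Intersecting with the event in Eq.~\eqref{eq:energy} gives Eq.~\eqref{eq:density}, provided that
\begin{equation}\label{eq:goal}
\xi_h(q)+\sum_k\sqrt{d_ke_k}+\mathsf s\ \ge\ F(r)-\eta/2.
\end{equation}

\subsection{The schedule}

For the first $K_1$ steps, take $n_k=0$ and $\rho_{k+1}=q^2+\chi(r)^2\xi_h'(\rho_k)$, so that $d_k=\chi(r)^2e_k$. This map is increasing and strictly convex. It has $r$ as a fixed point, with slope $\chi(r)^2\xi''(r)\le1$. Hence $\rho_k$ increases to $r$, uniformly on $[r_{\min},r_{\max}]$ by Dini's theorem. The sums over these steps telescope. Together with the first term of Eq.~\eqref{eq:entropy}, they contribute
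\[
\chi(r)\,\xi_h'(\rho_{K_1-1})+\tfrac12\ln(1-\rho_{K_1})\ \longrightarrow\ \chi(r)\,\xi_h'(r)+\tfrac12\ln(1-r).
\]

Next, divide $[\rho_{K_1},1]$ into $K_2$ equal steps, and take
\[
d_k=\min\{\rho_{k+1}-\rho_k,\ (1-\rho_{k+1})^2e_k\}.
\]
In particular, $d_{K-1}=0$. Every other step contributes at least $\sqrt{d_ke_k}-d_k/[2(1-\rho_{k+1})]\ge0$. Dropping the step $k=K_1$, we obtain a Riemann sum that converges uniformly, as $K_1,K_2\to\infty$, to
\[
\int_r^1\Big[\xi''\chi-\frac{\xi''\chi^2}{2(1-s)}\Big]ds=\frac12\int_r^1\xi''(s)(1-s)\,ds-L(r).
\]
Comparison with Eq.~\eqref{eq:F} gives Eq.~\eqref{eq:goal} for large fixed $K_1$ and $K_2$. This proves (i).

\subsection{Continuity and the end of the path}

Use the same $K_1$, $K_2$, and $w_k$ for all $r$. The coefficients are continuous in $r$, and the $e_k$ are bounded below on $[r_{\min},r_{\max}]$. Thus, w.o.p., every vector that is normalized has norm bounded below. By the Hessian bound, each of the $K$ steps is then a Lipschitz function of the earlier vectors, of $\sqrt{d_k}$ and $\sqrt{n_k}$, and of $B_h$, uniformly in $N$. Since $|B_h-B_{h'}|\le2|h-h'|^{1/2}$ w.o.p., this proves (ii).

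For (iii), keep the schedule of $r_{\min}$. Let $w_*$ be a new Gaussian vector, and start from the vector $m_0$ of norm $q(r_{\min})$ parallel to $\tau\cos\alpha+w_*\sin\alpha$. Let $\alpha$ run from $0$ to $\pi/2$ on a fine mesh. The same Lipschitz bound makes the steps small.

Given $(m_0,\tau)$, the law of the iteration is invariant under the rotations that fix $m_0$. Therefore $\la m_k,\tau\ra=\la m_0,\tau\ra+o(1)$ for all $k$. The analysis above is unchanged, except that the planted term in Eq.~\eqref{eq:energy} becomes $\xi(q\cos\alpha)\ge0$.

At $\alpha=\pi/2$ we have $\la m_k,\tau\ra=o(1)$. Since $\xi'(0)=0$, the gradients of $\cH$ and $\tilde\cH$ then differ by $o(1)$ along the iteration. Running the iteration with $\cH$ in place of $\tilde\cH$ thus moves the output by $o(1)$. This last output depends only on $\cH$ and the auxiliary noise, which proves (iii). \qed

\section{Comparison of the Two Potentials}\label{app:compare}

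We prove Lemma~\ref{lem:compare}. Write $a=r(q)$ and $b=r_b$, so that $\ell=b-a$ and $\chi=\xi''^{-1/2}$ on $[a,b]$. By Eq.~\eqref{eq:z0}, $U-V=\inf_z(\cP_q[z]-\cP_q[z_0])$. For any admissible $z$,
\begin{equation}\label{eq:diff}
\cP_q[z]-\cP_q[z_0]=\frac12\int_a^b\frac{(z-\chi)^2}{z\chi^2}\,ds+R[z],
\end{equation}
where $R$ collects the contributions of $[q^2,a]$ and $[b,1]$, including the boundary term at $q^2$.

We first show that $R\ge0$. On $[b,1]$ we have $z\le1-s=z_0\le\xi''^{-1/2}$, and $\xi''z+1/z$ decreases in $z$ over this range. On $[q^2,a]$, use the tangent bound $1/z-1/z_0\ge-\xi''(a)(z-z_0)$. The function $Q(s)=\xi'(s)-(s-q^2)\xi''(a)$ is decreasing there, and $Q(a)=0$ by Eq.~\eqref{eq:qr}. Twice the contribution of this interval is thus at least
\[
Q(q^2)\,[z(q^2)-z_0]+\int_{q^2}^aQ'(z-z_0)\,ds=-\int_{q^2}^aQ\,z'\,ds\ge0.
\]

The slope of $\chi$ on $[a,b]$ is close to $-\lambda\in(-1,0)$. If $\chi$ is concave there, $z_0$ is therefore admissible and $U=V$. In general, replace $z_0$ on $[a,b]$ by the chord of $\chi$. This gives an admissible $z$ with $R=0$ and $z-\chi=O(\ell^2)$, and hence $U-V\le C\ell^5$.

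For pure models, $\chi''>0$ on $[a,b]$. Let $M(s)=(s-a)^2(b-s)^2/12$, for which $\int M=\ell^5/360$ and $\int(M'')^2=\ell^5/180$. For concave $z$, two integrations by parts give $\int M''(\chi-z)\ge\int M\chi''$. By the Cauchy--Schwarz inequality,
\[
\int_a^b(z-\chi)^2\,ds\ge\frac{\chi''(a)^2\,\ell^5}{720}\,[1-O(\ell)].
\]
Since $z\le1-a=\chi(b)+\ell$ on $[a,b]$, Eq.~\eqref{eq:diff} gives $U-V\ge\chi''^2\ell^5[1-O(\ell)]/(1440\,\chi^3)$.

To attain this bound, let $z_1$ be the least-squares affine fit to $\chi$ on $[a,b]$, and take $z=\min\{\chi(a),z_1,1-s\}$. The integral in Eq.~\eqref{eq:diff} then equals the lower bound up to a factor $1+O(\ell)$. Outside $[a,b]$, $z$ differs from $z_0$ only on two intervals of length $O(\ell^2)$. There the integrand is $(z-z_0)[\xi''-1/(zz_0)]$, and both factors are $O(\ell^2)$. Hence $R=O(\ell^6)$.

Finally, at $T=\Td$ and $r=\qd$ we have $\chi=1/(p-1)$ and $\chi''=p(p-1)/[4(p-2)]$. Substitution gives the stated value of $\kappa$. \qed

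\begin{thebibliography}{99}
\bibitem{GWL} R. B. Griffiths, C.-Y. Weng, and J. S. Langer, Phys. Rev. \textbf{149}, 301 (1966).
\bibitem{KTW} T. R. Kirkpatrick, D. Thirumalai, and P. G. Wolynes, Phys. Rev. A \textbf{40}, 1045 (1989).
\bibitem{FP} S. Franz and G. Parisi, J. Phys. I France \textbf{5}, 1401 (1995).
\bibitem{MS} A. Montanari and G. Semerjian, J. Stat. Phys. \textbf{125}, 23 (2006).
\bibitem{Franz} S. Franz, J. Stat. Phys. \textbf{126}, 765 (2007).
\bibitem{BF} A. Barrat and S. Franz, J. Phys. A \textbf{31}, L119 (1998).
\bibitem{DSW} M. Dzero, J. Schmalian, and P. G. Wolynes, arXiv:0809.3988.
\bibitem{RBC} V. Ros, G. Biroli, and C. Cammarota, Europhys. Lett. \textbf{126}, 20003 (2019).
\bibitem{KD} J. Kent-Dobias, arXiv:2306.12779.
\bibitem{LI} A. V. Lopatin and L. B. Ioffe, arXiv:cond-mat/9907135.
\bibitem{Rizzo} T. Rizzo, Phys. Rev. B \textbf{104}, 094203 (2021).
\bibitem{CFMRZ} P. Charbonneau, G. Folena, E. M. Malatesta, T. Rizzo, and F. Zamponi, Phys. Rev. E \textbf{113}, 034107 (2026), arXiv:2505.00107.
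\bibitem{LRU} T. Louis-Sarrola, V. Ros, and P. Urbani, arXiv:2611.36284.
\bibitem{BAJ} G. Ben Arous and A. Jagannath, arXiv:1705.04243.
\bibitem{GJ} R. Gheissari and A. Jagannath, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{55}, 756 (2019).
\bibitem{BK} M. Badiei Khuzani, arXiv:2609.15157.
\bibitem{EMS} A. El Alaoui, A. Montanari, and M. Sellke, arXiv:2307.04659.
\bibitem{HMRW} B. Huang, S. Mohanty, A. Rajaraman, and D. X. Wu, arXiv:2411.09075.
\bibitem{FIKP} L. R. G. Fontes, M. Isopi, Y. Kohayakawa, and P. Picco, Ann. Appl. Probab. \textbf{8}, 917 (1998).
\bibitem{GGY} R. Gheissari, C. Grant, and T. Yu, arXiv:2604.20008.
\bibitem{ACO} D. Achlioptas and A. Coja-Oghlan, in \emph{Proc. 49th IEEE FOCS} (2008), p.~793.
\bibitem{Tal} M. Talagrand, Probab. Theory Relat. Fields \textbf{134}, 339 (2006).
\bibitem{Chen} W.-K. Chen, Electron. J. Probab. \textbf{18}, no.~94 (2013).
\bibitem{CS} A. Crisanti and H.-J. Sommers, Z. Phys. B \textbf{87}, 341 (1992).
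\bibitem{JS} M. Jerrum and A. Sinclair, SIAM J. Comput. \textbf{18}, 1149 (1989).
\bibitem{BGL} D. Bakry, I. Gentil, and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators} (Springer, 2014).
\bibitem{Wang} F.-Y. Wang, Probab. Theory Relat. Fields \textbf{109}, 417 (1997).
\bibitem{Subag} E. Subag, Commun. Pure Appl. Math. \textbf{74}, 1021 (2021).
\bibitem{EMSopt} A. El Alaoui, A. Montanari, and M. Sellke, Ann. Probab. \textbf{49}, 2922 (2021).
\bibitem{Sellke} M. Sellke, arXiv:2105.03506.
\bibitem{EMSsamp} A. El Alaoui, A. Montanari, and M. Sellke, arXiv:2310.08912.
\bibitem{HMP} B. Huang, A. Montanari, and H. T. Pham, arXiv:2404.15651.
\bibitem{Bolt} E. Bolthausen, Commun. Math. Phys. \textbf{325}, 333 (2014).
\end{thebibliography}

\end{document}
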